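\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examples}[thm]{Examples}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\op}{\mathrm{op}}

\begin{document}
\title[Fefferman's counting principle]{Fefferman's counting principle for polynomial Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the operators $T(D)+V(x)$, where $T$ and $V$ are arbitrary
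nonnegative polynomials, and more general sums of the same kind. We prove
that, up to arbitrarily small power losses, their eigenvalues are counted by
the disjoint canonical images of the unit cube which fit in the sublevel sets
of the symbol. We deduce that every subelliptic operator in this class has a
Weyl exponent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the eigenvalue counting function $N(\lambda)$ of
differential operators with polynomial coefficients, which we study by the
methods of tame geometry.

Weyl's rule compares $N(\lambda)$ with the volume of the set where the symbol
is at most $\lambda$. It fails when this set has thin parts, since the
uncertainty principle prevents a function from concentrating on them. For
instance, the volume is infinite for $-\Delta+x_1^2x_2^2$, while $N(\lambda)$
has order $\lambda^{3/2}\log\lambda$ \cite{simon}. Under the name of \emph{SAK
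principle}, Fefferman \cite[Chapter I]{fefferman} proposed a general
replacement for the volume: the number of disjoint images of the unit cube,
under suitable canonical transformations, which can be packed in the sublevel
set.

Fefferman and Phong established this principle in the setting of nonnegative
symbols of order two \cite{fp1,fp2}; see also \cite{lerner}. Two-sided estimates
for $N(\lambda)$ are also available for Schr\"odinger operators with polynomial
fields \cite{fefferman,mn}. These operators come from representations of
nilpotent groups, and \cite{bl} gives conjectural asymptotics for them. Many
other non-classical laws are obtained by treating some of the variables
semiclassically and the others through an operator-valued symbol
\cite{ivrii}. For anti-Wick operators, the bottom of the spectrum is described
in \cite{nicola}.

These methods do not apply to $T(D)+V(x)$ when $T$ and $V$ are both degenerate
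and of high degree. The symbol need not belong to any class of order two, the
Lie algebra generated by the two terms is in general infinite-dimensional, and
no variables are distinguished. As far as we know, it has remained open whether
Fefferman's principle counts the eigenvalues of such operators, and even whether
$\log N(\lambda)/\log\lambda$ has a limit when they are subelliptic.

\medskip

We answer both questions. Theorem \ref{thm:main} states that the counting
principle holds in every dimension and every degree, with no nondegeneracy
assumption and uniformly in the coefficients. The estimates lose a factor
$R^\eps$, where $\eps>0$ is arbitrary and $R$ bounds the coefficients and the
relevant region of phase space. We do not prove a version with losses by
constants only. The existence of the Weyl exponent is Corollary
\ref{cor:exponent}.

The main difficulty is the upper bound. It is not enough to produce one cube
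from one eigenfunction, because orthogonal eigenfunctions could give cubes which
overlap. We therefore replace the whole spectral subspace by a single function,
the kernel of a product of cutoffs. This kernel is an oscillatory integral with
semialgebraic data. The stability of constructible functions under parametric
integration \cite{clr,cm,ccrs} and a non-compensation argument show that it
correlates with one function of the form $1_O\ee^{\ii\psi}$, with $O$ and
$\psi$ definable. We then prove that the effective rank of such a kernel is at
most the volume of an associated subset of phase space.

Several of our tools have well-known antecedents. Pushing a measure forward by
the phase, in order to use the tameness of volumes, is an idea found in
\cite{ccmrs,bgzz}. Repeatedly cutting and bending phase space is the method of
\cite{fefferman,fp2}. Approximating symplectic maps by products of shears is a
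standard device of Anders\'en--Lempert theory \cite{forstneric}. What replaces
the symbolic calculus here is Proposition \ref{prop:transport}, which rests on
stationary phase in one variable at a time. Its exponents do not depend on the
complexity of the function being transported.

\medskip

Section \ref{sec:results} contains the definitions and the statements, and
Section \ref{sec:toolbox} the facts from o-minimal geometry that we use. In
Section \ref{sec:packets} we introduce packets, follow them through Fourier
transforms, and extract them from oscillatory integrals. Section
\ref{sec:boxes} is purely classical: it shows how to cover a tame set by few
canonical images of boxes. The rank estimate is proved in Section
\ref{sec:rank}, and the counting theorem in Section \ref{sec:proof}.

\section{Notation, definitions and main results}\label{sec:results}

We write $z=(x,\xi)$ for the points of $\R^{2d}$, and we set $\pi(z)=x$,
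$\omega=\sum\dd\xi_j\wedge\dd x_j$ and $D=-\ii\nabla$. The Lebesgue measure of a
set $X$ is $|X|$. Fourier transforms are unitary, and $\|\cdot\|$ is the $L^2$
norm.

\subsection{Polynomial Hamiltonians}

\begin{defn}[Words]
The \emph{elementary operators} on $L^2(\R^d)$ are the multiplications by
$\ee^{\ii\varphi(x)}$, where $\varphi$ is a real polynomial, and the Fourier
transforms $\mathcal F_j$ in one variable $x_j$. We associate with them the
symplectic maps
\[
(x,\xi)\longmapsto(x,\xi+\nabla\varphi(x))
\quad\text{and}\quad
(x_j,\xi_j)\longmapsto(\xi_j,-x_j).
\]
A \emph{word} $U$ is a finite product of elementary operators, and $\Psi_U$ is
the corresponding composition of maps. The \emph{length} of $U$ is the number of
factors. Its \emph{degree} and its \emph{coefficients} are those of the
polynomials $\varphi$ which occur in it.
\end{defn}

\begin{rem}\label{rem:affine}
The inverse of a word is a word. Every affine symplectic map with entries at
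most $R\ge2$ comes from a word of bounded length, of degree at most two, and with
coefficients $R^{O(1)}$. Indeed, the singular value decomposition reduces this
to translations, to a compact group, and to the maps
$(x_j,\xi_j)\mapsto(ax_j,\xi_j/a)$, which are products of four linear shears.
\end{rem}

\begin{defn}[Polynomial Hamiltonians]
A \emph{polynomial Hamiltonian} and its \emph{symbol} are given by
\[
H=\sum_{j=1}^pU_j^*\,V_j(x)\,U_j,\qquad
h=\sum_{j=1}^pV_j\circ\pi\circ\Psi_{U_j},
\]
where the $U_j$ are words and the $V_j$ are nonnegative polynomials on $\R^d$. We
say that $H$ has \emph{type $(m,R)$} if $p$ and all the lengths and degrees are
at most $m$, and all the coefficients are at most $R^m$ in absolute value.
\end{defn}

The main example is $T(D)+V(x)$, with symbol $T(\xi)+V(x)$. One may add to it
terms $(D_j-A_j(x))^{2k}$ with $A_j$ a real polynomial, since $D_j-A_j$ is
conjugate to $D_j$ by an elementary operator.

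Let $N(\lambda)$ be the supremum of the dimensions of the subspaces of the
Schwartz space on which $\langle Hf,f\rangle\le\lambda\|f\|^2$. If the
Friedrichs extension of $H$ has discrete spectrum and $\lambda$ is not an
eigenvalue, this is the number of eigenvalues below $\lambda$. In order to treat
all Hamiltonians, we also define $N(\lambda,R)$ by allowing only the subspaces
on which, in addition,
\begin{equation}\label{eq:confined}
\|1_{|x|>R}f\|+\|1_{|\xi|>R}\hat f\|\le\|f\|/\log R.
\end{equation}

\subsection{Canonical cubes}

\begin{defn}
A \emph{canonical cube of degree $n$} is the image of $(0,1)^{2d}$ under a
polynomial map $\Phi$ of degree at most $n$ which is injective on this cube and
satisfies $\Phi^*\omega=\omega$. Let $P_n(\lambda,R)$ be the largest number of
disjoint canonical cubes of degree $n$ contained in
\[
Y(\lambda,R)=\{z\in\R^{2d}:\ h(z)\le\lambda,\ |z|\le R\}.
\]
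A \emph{box} with \emph{radii} $r_1,\dots,r_d$ is a set
$E=\{z:\ |x_j|,|\xi_j|\le r_j\text{ for all }j\}$. It is \emph{thick} if all the
$r_j$ are at least $1$.
\end{defn}

A thick box $E$ contains at least $4^{-d}|E|$ disjoint unit cubes. We can now
state the counting principle.

\begin{thm}\label{thm:main}
Let $d,m\ge1$ and $\eps>0$. In the following statements, $H$ is any polynomial
Hamiltonian of type $(m,R)$ on $\R^d$, and $1\le\lambda\le R^m$.
\begin{enumerate}
\item For every $n$ and every $R\ge R_0(d,m,\eps,n)$,
\[
P_n(\lambda,R)\le R^\eps\,N(R^\eps\lambda,R^{1+\eps}).
\]
\item There exists $n=n(d,m,\eps)$ such that, for every $R\ge R_0(d,m,\eps)$,
\[
N(\lambda,R)\le R^\eps\,P_n(R^\eps\lambda,R^{1+\eps}).
\]
Moreover, if $N(\lambda,R)\ge1$, there are a thick box $E$ and a word $U$, with
$\Psi_U$ of degree at most $n$, such that
\[
\Psi_U(E)\subseteq Y(R^\eps\lambda,R^{1+\eps})
\quad\text{and}\quad |E|\ge R^{-\eps}N(\lambda,R).
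\]
\end{enumerate}
\end{thm}

\subsection{The Weyl exponent}

We call $H$ \emph{subelliptic} if there are $c,\delta>0$ such that, for all
Schwartz functions $f$,
\[
\langle Hf,f\rangle+\|f\|^2\ge
c\left(\||x|^\delta f\|^2+\||D|^\delta f\|^2\right).
\]
For such an $H$, fix $B\ge\max(1,1/\delta)$. Let $\mathcal V_n(\lambda)$ be the
supremum of the volumes of the thick boxes which some injective polynomial
symplectic map of degree at most $n$ sends into $Y(\lambda,\lambda^{2B})$. This
function is semialgebraic and eventually positive. Hence
$\mathcal V_n(\lambda)\sim c_n\lambda^{a_n}$, where $(a_n)$ is a nondecreasing
sequence of rational numbers, bounded by $4dB$.

\begin{cor}\label{cor:exponent}
For every subelliptic polynomial Hamiltonian,
\[
\lim_{\lambda\to+\infty}\frac{\log N(\lambda)}{\log\lambda}=\sup_n a_n.
\]
\end{cor}

\begin{proof}
By Chebyshev's inequality, $N(\lambda)=N(\lambda,\lambda^B)$ for large
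$\lambda$. Theorem \ref{thm:main}(2), with $R=\lambda^B$, gives
$N(\lambda)\le\lambda^{B\eps}\mathcal V_n(\lambda^{1+B\eps})$ for some
$n=n(\eps)$. Theorem \ref{thm:main}(1), with $R=\lambda^{2B}$, gives
$\mathcal V_n(\lambda)\le4^d\lambda^{2B\eps}N(\lambda^{1+2B\eps})$ for every $n$
and all large $\lambda$. Let $\eps$ tend to $0$.
\end{proof}

\begin{examples}\label{ex:simon}
If $T$ and $V$ tend to $+\infty$ at infinity, they grow at least like a power,
so $T(D)+V(x)$ is subelliptic. This condition is not necessary. The operator
$-\Delta+x_1^2x_2^2$ dominates $\frac12(-\Delta+|x_1|+|x_2|)$, so it is
subelliptic. The set $\{|x_j|\le\lambda^{1/4}/2,\ |\xi_j|\le\lambda^{1/2}/2\}$
is a linear symplectic image of a thick box, and it already accounts for the
exponent $3/2$ of \cite{simon}.
\end{examples}

\section{Toolbox}\label{sec:toolbox}

\subsection{Tame objects}

From now on $R$ is large, and all objects may depend on $R$. A set or a function
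is \emph{tame} if it belongs to a family definable in
$\R_{\mathrm{an},\exp}$, the family being independent of $R$. It is
\emph{tempered} if it is bounded by $R^{O(1)}$. All our words have bounded
length, bounded degree and tempered coefficients.

We use cell decomposition, definable choice and uniform finiteness freely
\cite{dm}. We also use two consequences of uniform finiteness \cite{yc}. A tame
subset of $[0,1]^q$ of dimension at most $k$ has $k$-dimensional measure $O(1)$.
If $k<q$, its $t$-neighbourhood has Lebesgue measure $O(t)$.

Finally, parametric integrals of integrable semialgebraic functions are
constructible, and hence definable in $\R_{\mathrm{an},\exp}$. See
\cite{clr,cm}, or \cite[Theorem 2.4]{ccrs} with $\mathbb K=\mathbb Q$.

\begin{rem}[Constants]\label{rem:constants}
The constants implicit in $O(\cdot)$, $\lesssim$ and $\asymp$ may depend on the
families involved. The letter $C$ denotes an \emph{exponent}, which may change
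from line to line. It depends only on dimensions, on the lengths and degrees of
the words and polynomials under discussion, and on parameters explicitly named.
\emph{It never depends on the definable families, nor on the exponents in the
bounds $R^{O(1)}$.} The letter $M$ denotes a tempered number which is at least a
fixed positive power of $R$. For large $R$, a factor $M$ therefore absorbs any
implicit constant and any power of $\log R$.
\end{rem}

\subsection{Regularity and charts}

\begin{lem}\label{lem:regular}
Let $F:(0,1)^q\to[-1,1]$ be tame, $n\in\N$ and $0<t<1$. Outside a tame set of
measure $O(t)$, every point is the centre of a ball of radius $t$, contained in
the cube, on which $F$ is $\mathcal C^n$ and
$|\partial^\gamma F|\le t^{-|\gamma|}$ for $|\gamma|\le n$.
\end{lem}

\begin{proof}
The function $F$ is $\mathcal C^n$ outside a tame set of dimension less than
$q$. Let $G=t^{|\gamma|}\partial^\gamma F$. On each line parallel to the $i$-th
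axis, $G$ has $O(1)$ intervals of monotonicity. The set where $|G|\le1$ and
$|\partial_iG|>1/t$ therefore has measure $O(t)$. Take the $t$-neighbourhood of
the union of all these sets and of the boundary of the cube.
\end{proof}

Suppose that $F>0$, that $F$ and $1/F$ are tempered, and that $t\le1/M$.
Applying the lemma to a multiple of $\log F$, we obtain on the same kind of balls
\begin{equation}\label{eq:relative}
|\partial^\gamma F|\le t^{-2|\gamma|}F.
\end{equation}

\begin{defn}
A \emph{chart} is a tame tempered $\mathcal C^2$ diffeomorphism $X$ from
$(0,1)^q$ onto an open set $O\subseteq\R^q$, such that $|\det X'|\asymp|O|$ and
$1/|O|$ is tempered. It is \emph{cylindrical} if
\[
X(s',\sigma)=\big(X_0(s'),\ x_0(s')+\sigma\ell(s')\big),
\]
where $X_0$ is a chart and $\ell>0$ is constant up to a factor $2$.
\end{defn}

\begin{lem}\label{lem:charts}
Let $n\in\N$. Up to a set of measure $R^{-n}$, every tame tempered subset of
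$\R^q$ is the disjoint union of the images of $(\log R)^{O(1)}$ cylindrical
charts. Finitely many given tame functions may be assumed to be $\mathcal C^2$
on each image.
\end{lem}

\begin{proof}
Take a $\mathcal C^2$ cell decomposition. Split the base of each open cell
according to the dyadic size of the length of the fibre. Discard the part where
this length is below a large negative power of $R$, and argue by induction on
$q$.
\end{proof}

\section{Preparation of oscillatory functions}\label{sec:packets}

\subsection{Packets}

\begin{defn}
A \emph{packet} on $\R^q$ consists of a chart $X$, with image $O$, and of a tame
tempered real $\mathcal C^2$ function $\psi$ on $O$. We identify it with the
unit vector
\[
a=|O|^{-1/2}\,1_O\,\ee^{\ii\psi},
\]
and we write $X_a,O_a,\psi_a$ when needed. Functions on $O$ are also regarded as
functions of $s\in(0,1)^q$. Define the symplectic map
\[
Z_a:(0,1)^q\times\R^q\longrightarrow\R^{2q},\qquad Z_a(s,c)=(X(s),\xi),
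\]
by the relation $\xi\cdot\dd X=\dd\psi+c\cdot\dd s$. The \emph{cell} of $a$ is
the image of $(0,1)^q\times[-1,1]^q$.

Let $\alpha$ be a differential form on $\R^{2q}$ with polynomial coefficients;
this includes polynomial functions. Its \emph{size on $a$} is
\[
\|\alpha\|_a=\sup\big\{|Z_a^*\alpha|(s,c):\ s\in(0,1)^q,\ c\in[-1,1]^q\big\}.
\]
We let $\deg\alpha$ be the sum of its degree as a form and of the degree of its
coefficients.
\end{defn}

The coefficients of $Z_a^*\alpha$ are polynomials in $c$ of degree at most
$\deg\alpha$. Hence
\begin{equation}\label{eq:fibre}
|Z_a^*\alpha|(s,c)\lesssim(1+|c|)^{\deg\alpha}\|\alpha\|_a
\qquad\text{for all }c\in\R^q.
\end{equation}
A \emph{subpacket} of $a$ is obtained by restricting the chart to a subcube
$s_0+(0,t)^q$ and rescaling. Its map is $(s,c)\mapsto Z_a(s_0+ts,c/t)$.

We say that $f\in L^2$ is an \emph{$M$-combination} of packets $b_i$, taken from
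one definable family, if there is a finite sum such that
\[
\Big\|f-\sum c_ib_i\Big\|\lesssim1/M,\qquad\sum|c_i|\le M^C.
\]
Such decompositions can be composed, by replacing $M$ with a power of $M$ at the
second step. We often use them as follows. If $\|g\|\le1$,
$|\langle f,g\rangle|\ge1/M$, and $f$ is an $M^2$-combination of the $b_i$, then
$|\langle b_i,g\rangle|\ge M^{-C}$ for some $i$.

\begin{lem}\label{lem:restrict}
Let $a,b$ be packets such that $O_b\subseteq O_a$, $|O_b|\ge\theta|O_a|$, and
$u=\psi_a-\psi_b$ satisfies $|u|\le M$ on $O_b$. Let $B$ be a tame function with
$|B|\le M$. Then $Bb$ and $B\ee^{\ii u}b$ are $M$-combinations of subpackets $b'$
of $b$, of side $M^{-C}$, with the following properties.
\begin{enumerate}
\item $B$ does not vanish on $O_{b'}$, and
$\|\alpha\|_{b'}\lesssim(\theta^{-4}M^C)^{\deg\alpha}\|\alpha\|_a$ for all
$\alpha$.
\item $\|\dd z_l\|_{b'}\le M^C\|z_l\|_b$ for every coordinate function $z_l$.
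\item Finitely many given tame tempered functions $F$ have tempered derivatives,
up to a given order, in the chart of $b'$. If moreover $F>0$ and $1/F$ is
tempered, then $F$ is constant up to a factor $2$ and these derivatives are
$O(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\tau=X_a^{-1}\circ X_b$ is bounded, and $|\det\tau'|\gtrsim\theta$.
After normalizing, apply Lemma \ref{lem:regular} with $t=M^{-4}$ to the following
functions: $\tau$, $u$, $B$, $1_{B\ne0}$, the coefficients of the functions
$z_l\circ Z_b$ (which are affine in $c$), and the functions $F$. Use
\eqref{eq:relative} where it applies.

Cut the cube into subcubes of side $\asymp t^3$, and discard those contained in
the exceptional set. On each remaining subcube, replace $B$ or $B\ee^{\ii u}$ by
one of its values. The error is $O(1/M)$ in $L^2$, and (2) and (3) hold. Finally,
\[
Z_b(s,c)=Z_a\big(\tau(s),\ \tau'(s)^{-T}(c-\nabla u(s))\big).
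\]
For $s$ in a remaining subcube and $|c|\lesssim t^{-3}$, the inner map and its
first derivatives are bounded by $\theta^{-2}M^C$. Thus (1) follows from
\eqref{eq:fibre}.
\end{proof}

\subsection{Transport of packets}

\begin{prop}\label{prop:transport}
Let $a$ be a packet and $U$ be a word on $\R^q$. Then $Ua$ is an $M$-combination
of packets $b$ such that
\[
\|\alpha\|_b\lesssim M^{C\deg\alpha}\,\|\Psi_U^*\alpha\|_a
\qquad\text{for all }\alpha.
\]
The exponents depend only on $q$ and on the length and degree of $U$.
\end{prop}

\begin{proof}
It suffices to treat elementary operators. If $U=\ee^{\ii\varphi}$, then $Ua$ is
a packet and $Z_{Ua}=\Psi_U\circ Z_a$. Let then $U=\mathcal F_q$ and
$\Psi=\Psi_U$. Write $\tau$ for the variable dual to $x_q$. The map $\Psi$ pulls
the form $\xi\cdot\dd x$ back to $\xi\cdot\dd x-\dd(x_q\tau)$.

By Lemmas \ref{lem:charts} and \ref{lem:restrict}, after discarding the charts
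of relative measure less than $M^{-3}$, we may assume that the chart of $a$ is
cylindrical. We may also assume that $\psi$ is $\mathcal C^5$ in $(s',\sigma)$,
with tempered derivatives. Separate the sets $\psi_{\sigma\sigma}>1$,
$\psi_{\sigma\sigma}<-1$ and $|\psi_{\sigma\sigma}|\le1$, and apply Lemma
\ref{lem:restrict}(3) to $\max(1,|\psi_{\sigma\sigma}|)$. In the chart of each
resulting packet, either $|\psi_{\sigma\sigma}|\lesssim M^4$, or
\begin{equation}\label{eq:curved}
|\psi_{\sigma\sigma}|\asymp\kappa\ge M^4,\qquad
|\partial^\gamma\psi_{\sigma\sigma}|\lesssim\kappa\quad(|\gamma|\le3).
\end{equation}
We treat the two cases in turn.

\smallskip
$\bullet$ In the first case, $\psi$ differs by $O(M^4)$ from a function which is
affine in $\sigma$. By Lemma \ref{lem:restrict} we may assume that
$\psi=\psi_0(s')+\beta(s')x_q$. Put $v=\ell(\tau-\beta)$. Then
\[
\mathcal F_qa=(2\pi|O|)^{-1/2}\,\ell\,S(v)\,\ee^{\ii\chi},\qquad
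S(v)=\int_0^1\ee^{-\ii v\sigma}\dd\sigma,\qquad
\chi=\psi_0-\frac{vx_0}{\ell}.
\]
With an error $O(1/M)$, we restrict to $|v|\le M^2$ and replace $S$ by a constant
on each interval of length $M^{-2}$. Up to a constant and the tame factor $\ell$,
each piece is a packet $b$ with phase $\chi$, whose chart is given by $(s',v)$.
Since $\psi-x_q\tau=\chi-v\sigma$, we have, before rescaling $v$,
\[
Z_b(s',v;\,c',-\sigma)=\Psi\circ Z_a(s',\sigma;\,c',v).
\]
Here $Z_a$ is a polynomial of degree at most two in $(\sigma,c',v)$, and we use
its polynomial extension to all $\sigma\in\R$. The cell of $b$ corresponds to
$|\sigma|,|v|\lesssim M^2$. This gives the estimate on sizes. Lemma
\ref{lem:restrict} removes the factor $\ell$.

\smallskip
$\bullet$ Assume \eqref{eq:curved}. Let $b$ be the packet with chart
$(s',\sigma)\mapsto(X_0(s'),\tau)$, where $\tau=\psi_\sigma/\ell$ and
$M^{-3}<\sigma<1-M^{-3}$, and with phase $\chi=\psi-x_q\tau$. By stationary phase
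in one variable \cite[Lemmas 3.1, 3.2 and 3.4]{gk}, the integral
$\int_0^1\ee^{\ii(\psi-v\sigma)}\dd\sigma$ differs from its leading term by
\[
O\big(\min(\kappa^{-1/2},\ 1/\operatorname{dist}(v,\partial I))\big),
\]
where $I$ is the range of $\psi_\sigma(s',\cdot)$ and the leading term is zero
for $v\notin I$. This error is $O(\kappa^{-1/4})$ in $L^2(\dd v)$. Consequently
$\|\mathcal F_qa-Bb\|\lesssim1/M$ for a tame function $B=O(1)$.

To compare the cells, write $\sigma_a$ and $\sigma_b$ for the last chart
variables of $a$ and $b$, and put
\[
G(s',\sigma_a,\sigma_b)=\psi(s',\sigma_a)-\psi(s',\sigma_b)
-(\sigma_a-\sigma_b)\psi_\sigma(s',\sigma_b).
\]
The relation $Z_b(s',\sigma_b;c_b)=\Psi\circ Z_a(s',\sigma_a;c_a)$ holds when
\[
\sigma_a=\sigma_b-\frac{c_{b,q}}{\psi_{\sigma\sigma}(s',\sigma_b)},\qquad
c_{a,q}=\psi_\sigma(s',\sigma_b)-\psi_\sigma(s',\sigma_a),\qquad
c_a'=c_b'-\partial_{s'}G.
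\]
Indeed, these equations say that $\dd G+c_a\cdot\dd s_a=c_b\cdot\dd s_b$. For
bounded $c_b$ we have $\sigma_a-\sigma_b=O(1/\kappa)$, so that
$\sigma_a\in(0,1)$. By \eqref{eq:curved} and Taylor's formula, the map
$(s',\sigma_b,c_b)\mapsto(s',\sigma_a,c_a)$ and its first derivatives are $O(1)$.
Hence $\|\alpha\|_b\lesssim\|\Psi^*\alpha\|_a$. Lemma \ref{lem:restrict} removes
the factor $B$.
\end{proof}

If $V$ is a polynomial on $\R^q$, then $|V|\le\|V\circ\pi\|_b$ on the support of
a packet $b$. We obtain the following consequence.

\begin{cor}\label{cor:tail}
Let $a$ be a packet, $B=O(1)$ be a tame function, $U$ be a word and $V$ be a
polynomial. The $L^2$ norm of $U(Ba)$ on the set
$\{|V|>M^C\|V\circ\pi\circ\Psi_U\|_a\}$ is $O(1/M)$.
\end{cor}

\subsection{A non-compensation argument}

\begin{prop}\label{prop:extract}
Let $\Sigma\subseteq\R^q\times\R^{q'}$ be a tempered semialgebraic set of bounded
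complexity, and let $\varphi$ be a real polynomial of bounded degree with
tempered coefficients. Suppose that
\[
K(x)=\int_{\Sigma_x}\ee^{\ii\varphi(x,y)}\dd y
\]
satisfies $\|K\|\gtrsim1$. Then, for every $\eps>0$, there is a packet $a$ with
$|\langle K,a\rangle|\ge R^{-\eps}\|K\|$.
\end{prop}

\begin{proof}
Let $R^{C_0}$ bound the measures of the fibres $\Sigma_x$ and of the support of
$K$. Put $\Lambda=R^{\eps_1}$ and $t=R^{-\eps_2}$, where $\eps_2$ is small in
terms of $\eps$ and $q$, and $\eps_1$ is much smaller. We choose an order of
differentiability $n$ last. A quantity is called negligible if, by the choice of
$n$, it can be made smaller than any fixed negative power of $R$.

\smallskip
\emph{Step 1: a short sum of exponentials.} The function
$F(x,\tau)=|\{y\in\Sigma_x:\varphi(x,y)\le\tau\}|$ is tame, and
$K(x)=\int\ee^{\ii\tau}\,\dd_\tau F$. There are $O(1)$ tame tempered functions
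$\tau_i(x)$ outside of which $F(x,\cdot)$ is $\mathcal C^{n+2}$, and its
derivatives of order at most $n+1$ are monotone and of constant sign on each
interval. By the mean value theorem,
\[
|\partial_\tau^lF|\lesssim R^{C_0}\big(\min_i|\tau-\tau_i(x)|\big)^{-l}
\qquad(l\le n+1).
\]
Let $\chi$ be a piecewise polynomial $\mathcal C^n$ function which is $0$ on
$[-1,1]$ and $1$ outside $[-2,2]$. Put
$\chi_x(\tau)=\prod_i\chi((\tau-\tau_i(x))/\Lambda)$. Integration by parts gives
$\int\ee^{\ii\tau}\chi_x\,\dd_\tau F=O(R^{C_0}\Lambda^{-n})$.

Cut the support of $1-\chi_x$ into $O(\Lambda^2)$ intervals of length at most
$1/\Lambda$, with tame left endpoints $\psi_j(x)$. On each of them, replace
$\ee^{\ii(\tau-\psi_j)}$ by its Taylor polynomial of degree $n$. Up to a
negligible error,
\[
K=\sum_{j\le J}A_j\ee^{\ii\psi_j},\qquad J=\lceil\Lambda^3\rceil,\qquad
|A_j|\lesssim R^{C_0},
\]
where some terms may be zero. Each $A_j$ is a parametric integral of a
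semialgebraic function, evaluated at tame parameters. Hence all the $A_j$ and
$\psi_j$ belong to one definable family. The $A_j$ may be much larger than $K$,
so we must rule out compensations between the terms.

\smallskip
\emph{Step 2: a regular chart.} Given a chart $X$ with image $O$, let
$\tilde K$ and $\tilde A_j$ be the functions $K$ and $A_j$, read in the chart and
multiplied by $|\det X'|/|O|$. Put $u_{jk}=\psi_j-\psi_k$ and
$w_{jk}=(1+|\nabla u_{jk}|^2)^{1/2}$. Lemma \ref{lem:regular} shows first that
$w_{jk}$ is tempered outside a tame set of measure $O(t)$. We then apply it to
$\tilde A_j$ and $\nabla u_{jk}/w_{jk}$, and we apply \eqref{eq:relative} to
$w_{jk}$. We obtain $J^2$ tame sets of measure $O(t)$ such that
\begin{equation}\label{eq:phases}
|\partial^\gamma\tilde A_j|\lesssim R^{C_0}t^{-|\gamma|},\qquad
|\partial^\gamma\nabla u_{jk}|\lesssim t^{-2|\gamma|}w_{jk}
\qquad(|\gamma|\le n)
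\end{equation}
on every ball of radius $t$ centred outside their union.

Start with a chart carrying a fraction at least $1/J$ of $\|K\|^2$. If the union
of the exceptional sets carries more than half of the mass of the chart, apply
Lemma \ref{lem:charts} to the heaviest of them, pass to the heaviest new chart,
and repeat. After $l$ repetitions,
\[
J^{-3(l+1)}\|K\|^2\le\int_O|K|^2\lesssim R^{3C_0}t^l.
\]
If $J^3\le t^{-1/2}$, the process stops with $l\le6C_0/\eps_2+2$. We choose
$\eps_1$ so small that $J^{3(l+1)}\le1/t$. In the last chart we can then find a
smooth function $0\le\phi\le1$, adapted to a cube of side $\asymp t^3$ on which
\eqref{eq:phases} holds, such that
\[
|O|\,\|\phi\tilde K\|^2\gtrsim t^{3q+1}\|K\|^2.
\]

\smallskip
\emph{Step 3: separating the phases.} On this cube, $\nabla u_{jk}$ is constant
up to $O(tw_{jk})$. Join $j$ and $k$ if $w_{jk}\le t^{-4}$ at its centre. For a
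connected component $\Gamma$ of the resulting graph, let
$K_\Gamma=\sum_{j\in\Gamma}\tilde A_j\ee^{\ii\psi_j}$. For different components,
the inner products of the functions $\phi K_\Gamma$ are negligible, since each
integration by parts gains a factor $t$. Hence some $\Gamma$ satisfies
\[
|\langle\tilde K,\phi^2K_\Gamma\rangle|\gtrsim\|\phi K_\Gamma\|^2
\gtrsim J^{-1}\|\phi\tilde K\|^2.
\]
Fix $j\in\Gamma$. We have $w_{jk}\lesssim Jt^{-4}\le t^{-5}$ for all
$k\in\Gamma$. The function $f=\phi^2K_\Gamma\ee^{-\ii\psi_j}$ therefore satisfies
$|\partial^\gamma f|\lesssim JR^{C_0}t^{-5|\gamma|}$. Its Fourier series on the
unit cube has a negligible tail beyond the frequency $t^{-6}$. The remaining
coefficients have $\ell^1$ norm $O(t^{-3q}\|\phi K_\Gamma\|)$. Thus, for some
$\mu\in\mathbb Z^q$,
\[
|O|^{1/2}\,\big|\langle\tilde K,\ee^{\ii(\psi_j+2\pi\mu\cdot s)}\rangle\big|
\gtrsim t^{5q+1}\|K\|.
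\]
The left-hand side is the modulus of the inner product of $K$ with
$|O|^{-1/2}1_O\ee^{\ii(\psi_j+2\pi\mu\cdot s)}$. A last application of Lemma
\ref{lem:charts} makes the phase $\mathcal C^2$.
\end{proof}

\section{Covering tame sets by canonical boxes}\label{sec:boxes}

\subsection{Sets of small measure}

\begin{lem}\label{lem:thin}
Let $A,n\ge1$ be integers, and let $\Sigma\subseteq[-1,1]^q$ be tame of measure
$O(\theta)$, with $\theta$ small. Then $\Sigma$ is a disjoint union of $O(1)$
tame sets, each of which has the following property. There are an index $i$, a
tame function $F$ of $w'=(w_1,\dots,w_{i-1})$, and a number
$t=\theta^{(2A)^{-l}}$ with $1\le l\le q$, such that at each point $w$ of the set
\[
|w_i-F(w')|\le t^A,
\]
and $F$ is $\mathcal C^n$, with $|\partial^\gamma F|\lesssim t^{-|\gamma|}$, on
the ball of radius $t$ centred at $w'$.
\end{lem}

\begin{proof}
Let $t=\theta^{1/(2A)}$ and $w'=(w_1,\dots,w_{q-1})$. The set of $w'$ whose fibre
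has measure greater than $t^A$ has measure $O(t^A)$. Over the other $w'$, each
point of $\Sigma$ is within $t^A$ of one of the $O(1)$ endpoints $F(w')$ of the
components of its fibre. Apply Lemma \ref{lem:regular} to these functions. This
handles all the points except those lying over a tame subset of $[-1,1]^{q-1}$
of measure $O(t)$. If $q=1$ there are none. Otherwise we use induction, with $t$
in place of $\theta$.
\end{proof}

For a box $E\subseteq\R^{2k}$ with radii $r_1\ge\dots\ge r_k$, the
\emph{normalized coordinates} are
\[
w=(x_1/r_1,\ \xi_1/r_1,\ \dots,\ x_k/r_k,\ \xi_k/r_k).
\]
All radii and their inverses are assumed to be tempered. The order of the
variables matters: a graph over variables with larger radii can be straightened
by a symplectic map which is controlled in normalized coordinates.

\begin{prop}\label{prop:shrink}
Let $n\ge2$, let $\theta$ be a fixed negative power of $R$, and let
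$\Sigma\subseteq E$ be tame of measure $O(\theta|E|)$. Then $\Sigma$ is a
disjoint union of $O(1)$ tame sets $\Sigma_\iota$, each equipped with a number
$\rho$ such that
\[
\theta^{1/(2n)}\le\rho\le\theta^{c},\qquad c=c(n,k)>0,
\]
and the following holds. Measure distances in normalized coordinates. For every
cube $Q$ of side $\rho$, the $\rho^n$-neighbourhood of $\Sigma_\iota\cap Q$ is
contained in a set $\Psi_U(E')$. Here $U$ is a word whose length and degree are
bounded in terms of $n$ and $k$, and $E'$ is a box with
\[
|E'|\lesssim\rho^n|E|,\qquad\min_jr_j'\gtrsim\rho^nr_k.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:thin} with order $n+1$ and with $A$ to be chosen. Fix one of
the resulting sets, with its data $i,F,t$, and a point $w_0$ in it. Put
$u=w-w_0$. Let $G$ be the Taylor polynomial of degree $n$ of
$u_i-F(w_0'+u')+F(w_0')$, and let $L$ be its linear part. The coefficient of
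$u_i$ in $L$ is $1$. With $j=\lceil i/2\rceil$, the polynomial $G$ involves only
$u_1,\dots,u_{2j}$.

For a polynomial $K$ in these variables, the Hamiltonian field of $r_j^2K$ is
\[
X_K=\sum_{l\le j}\frac{r_j^2}{r_l^2}
\left(\partial_{2l}K\,\partial_{2l-1}-\partial_{2l-1}K\,\partial_{2l}\right).
\]
The ratios $r_j^2/r_l^2$ are at most $1$, and the constant field $X_L$ has norm
at least $1$.

Suppose that $G=L+G_e+O(|u|^{e+1})$, with $G_e$ homogeneous of degree $e\ge2$.
Solve $X_LK=G_e$ with $K$ homogeneous of degree $e+1$. Write
$K=\sum_\nu c_\nu\ell_\nu^{e+1}$, where the $\ell_\nu$ are fixed linear forms in
$u_1,\dots,u_{2j}$. The time-one map of each summand is
\[
u\longmapsto u+(e+1)c_\nu\,\ell_\nu(u)^e\,X_{\ell_\nu}.
\]
It comes from a word, by Remark \ref{rem:affine}. The composition of these maps
is $u+X_K+O(|u|^{e+1})$. Since $X_KL=-G_e$, composing $G$ with it removes the
term $G_e$.

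Doing this for $e=2,\dots,n$, we obtain a map $\Phi$, coming from a word, such
that
\[
\Phi^{\pm1}(u)=u+O(t^{-C_0}|u|^2),\qquad
G\circ\Phi(u)=L(u)+O(t^{-C_0}|u|^{n+1})\qquad(|u|\le1).
\]
Here $C_0\ge n+1$ is an integer depending only on $n$ and $k$. Put
$\rho=t^{2C_0}$ and $A=2nC_0$, so that $t^A=\rho^n$.

On the $\rho^n$-neighbourhood of the part of our set which lies in a cube of side
$\rho$ containing $w_0$, we have $|u|\lesssim\rho$ and $|G|\lesssim|L|\rho^n$.
Its image under $\Phi^{-1}$ lies in $\{|u|\le1,\ |L(u)|\lesssim|L|\rho^n\}$. This
set is contained in an ellipsoid which has, in normalized coordinates, one
semi-axis $\asymp\rho^n$ and the others $\asymp1$. In the original coordinates,
the ellipsoid has volume $\asymp\rho^n|E|$ and contains a ball of radius
$\gtrsim\rho^nr_k$. The symplectic normal form of ellipsoids and linear
non-squeezing \cite[Section 2.4]{ms} give the box $E'$.
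\end{proof}

\subsection{Arbitrary tame sets}

\begin{prop}\label{prop:cover}
Let $Y\subseteq\{|z|\le R^2\}$ be a tame subset of $\R^{2d}$, and let
$0<\eps<1$. There are at most $R^\eps$ sets $\Psi_U(E)\subseteq Y$ which cover
$Y$ up to a set of measure $R^{-3}$. Here the $E$ are boxes, and the lengths and
degrees of the words $U$ are bounded in terms of $d$ and $\eps$.
\end{prop}

\begin{proof}
Let $\theta=R^{-\eps/(8d)}$. Choose $n$ so that $\beta=3d/n$ satisfies
$(4d+4)\beta\le\eps/4$. We construct a tree of sets $\Psi_U(E)$, whose root is
the box with radii $R^2$. A node with $|E|<R^{-4}$ is terminal.

At any other node, cut $E$ into normalized cubes of side $\asymp\theta$, and keep
those contained in $\Psi_U^{-1}(Y)$. The rest of $E\cap\Psi_U^{-1}(Y)$ lies in
the $O(\theta)$-neighbourhood of the boundary of $\Psi_U^{-1}(Y)$. This is a tame
subset of $E$ of measure $O(\theta|E|)$. Proposition \ref{prop:shrink} covers it
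by canonical images of boxes $E'$, which define the children of the node. They
satisfy
\[
\sum_{E'}(|E'|/|E|)^\beta\lesssim\sum_\iota\rho_\iota^{-2d}\rho_\iota^{3d}=o(1).
\]
Volumes decrease by a fixed power of $R$ at each generation, so the number of
generations is bounded in terms of $d$ and $\eps$. In each generation,
$\sum|E|^\beta\lesssim R^{4d\beta}$. There are therefore $O(R^{\eps/4})$
non-terminal nodes, and the terminal ones have total volume $O(R^{-4+\eps/4})$.
We have kept $O(R^{\eps/2})$ translates of boxes, and their images are the
required sets.
\end{proof}

The boxes of this covering need not be thick. The next lemma selects a thick
one. Recall that a map $Z$ is \emph{Poisson} if
$\{f\circ Z,g\circ Z\}=\{f,g\}\circ Z$ for all smooth $f,g$.

\begin{lem}\label{lem:thick}
Let $Y$ be as above, $M=R^\eps$ with $0<\eps<1$, and $v\ge1/R$. Let
$Z:(0,1)^q\to Y$ be a tame $\mathcal C^1$ map. Suppose that $Z$ is Poisson for a
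constant Poisson structure on the cube whose coefficients are $O(M^{-8})$, and
that $|Z^*\omega^d|\gtrsim v$ on a set of measure $\gtrsim1/M$. Then one of the
boxes $E$ of Proposition \ref{prop:cover} is thick and satisfies
$|E|\ge M^{-C}v$.
\end{lem}

\begin{proof}
On a tame set $G$ of measure $\gtrsim1/M$, one fixed minor of order $2d$ of $Z'$
has modulus $\gtrsim v$. By Fubini's theorem, the area formula and uniform
finiteness, the part of $G$ which is mapped into the uncovered set has measure
$O(R^{-3}/v)=o(1/M)$. Hence a tame subset of $G$ of measure $\gtrsim M^{-2}$ is
mapped into a single set $\Psi_U(E)$.

Let $x_j,\xi_j$ denote the components of $\Psi_U^{-1}\circ Z$. They are bounded
by $r_j$ on this subset. Lemma \ref{lem:regular}, with $t=M^{-3}$, gives a point
of it where $|\dd x_j|,|\dd\xi_j|\lesssim M^3r_j$ for all $j$. At this point,
\[
1=|\{x_j,\xi_j\}|\lesssim M^{-2}r_j^2,\qquad
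v\lesssim|Z^*\omega^d|\lesssim M^{6d}|E|.\qedhere
\]
\end{proof}

\section{The rank of a packet}\label{sec:rank}

We regard a function $g(x,y)$ on $\R^d\times\R^{d'}$ as the kernel of an
operator from $L^2(\R^{d'})$ to $L^2(\R^d)$, of norm $\|g\|_\op$. For a packet
$b$ on this product, the symbols $x_j,\xi_j,\omega$ always refer to the phase
space of the first factor. Put
\[
v(b)=\|\omega^d\|_b.
\]
This number plays the role of the volume of the projection of the cell of $b$ to
that phase space. The composition of $Z_b$ with this projection is Poisson, so
that $|Z_b^*\omega^d|\gtrsim1$ everywhere.

\begin{prop}\label{prop:rank}
Let $b$ be a packet on $\R^d\times\R^{d'}$ with
$\|x_j\|_b,\|\xi_j\|_b\le R^2$ for all $j$. Suppose that
\[
\|g\|\le1,\qquad\|g\|_\op\le\nu^{-1/2},\qquad|\langle b,g\rangle|\ge1/M.
\]
Then, for every $\eps>0$,
\[
\nu\le M^CR^\eps\,v(b),\qquad C=C(d,d',\eps).
\]
\end{prop}

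\begin{proof}
Say that a thick box $E$ \emph{bounds} $b$ if $\|x_j\|_b,\|\xi_j\|_b\le r_j$ for
all $j$. In that case
\begin{equation}\label{eq:trivial}
\nu\le M^C|E|.
\end{equation}
Indeed, let $\Pi$ be the product of the cutoffs to the sets
$\{|x_j|\le M^Cr_j\ \forall j\}$ and $\{|D_j|\le M^Cr_j\ \forall j\}$. Corollary
\ref{cor:tail} gives $\|b-\Pi b\|\lesssim M^{-2}$. Thus
\[
1/M\lesssim\|\Pi^*g\|\le\|\Pi\|_{\mathrm{HS}}\|g\|_\op\le M^C(|E|/\nu)^{1/2},
\]
where the Hilbert--Schmidt norm is taken on $L^2(\R^d)$.

Fix a small $\eta>0$ and a large integer $n\ge64d^2$, depending on $d$ and
$\eps$. The box with radii $R^2$ bounds $b$. By \eqref{eq:trivial}, we may
therefore assume that $M\le R^{\eps'}$, with $\eps'=\eps'(d,d',\eps)>0$ as small
as we wish.

We prove the following claim. \emph{If $E$ bounds $b$ and
$|E|>R^{(4d+1)\eta}v(b)$, then there are new data $b',g',\nu'$, with $M^C$ in
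place of $M$ and at most $d$ additional variables in the second factor, and a
thick box $E'$ bounding $b'$, such that}
\begin{equation}\label{eq:step}
|E'|\le\rho^{n/2}|E|,\qquad\nu'\ge\rho^{3d}\nu,\qquad
v(b')\le\rho^{-17d^2}v(b),
\end{equation}
\emph{where $\rho\le R^{-c}$ and $c=c(d,n,\eta)>0$.} The proof below does not use
the initial bound $R^2$, and neither does that of \eqref{eq:trivial}.

The claim implies the proposition. We iterate it, starting from the box with
radii $R^2$. Thick boxes have volume at least $1$, so the successive values of
$\rho$ satisfy $\prod\rho^{-n/2}\lesssim R^{4d}$. In particular, the number of
steps is bounded in terms of $d$ and $\eps$, and so we can choose $\eps'$ to make
every factor $M^C$ below smaller than $R^c$ and $R^{\eta/2}$. When the process
stops, \eqref{eq:trivial} gives, for the initial data,
\[
\nu\le M^CR^{(4d+1)\eta}\,v(b)\prod\rho^{-20d^2}
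\le M^CR^{(4d+1)\eta+160d^3/n}\,v(b).
\]
It remains to prove the claim.

\smallskip
\emph{Step 1: the variables with large radii.} Order the radii so that
$r_1\ge\dots\ge r_d$, and let $r_1,\dots,r_k$ be those which are at least
$R^\eta$. Since $v(b)\gtrsim1$, we have $k\ge1$. By Lemma \ref{lem:restrict}(2),
at the cost of factors $M^C$, we may assume that
$\|\dd x_j\|_b,\|\dd\xi_j\|_b\le M^Cr_j$.

In the variables $(s,c)$, contract $Z_b^*\omega^d$ with the Hamiltonian fields of
$x_j\circ Z_b$ and $\xi_j\circ Z_b$, for all $j>k$. The result is a nonzero
constant multiple of the pullback of
$\Omega=\bigwedge_{j\le k}\dd x_j\wedge\dd\xi_j$. Hence
\begin{equation}\label{eq:small}
\frac{\|\Omega\|_b}{\prod_{j\le k}r_j^2}
\le M^C\,\frac{v(b)}{|E|}\prod_{j>k}r_j^4\le M^CR^{-\eta}.
\end{equation}

\smallskip
\emph{Step 2: making these variables commute.} Add $k$ variables
$\bar x_1,\dots,\bar x_k$ to the second factor, with dual variables $\bar\xi_j$,
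and let $e$ be the packet $1_{(0,1)^k}(\bar x)$. The $2k$ linear forms
\[
\zeta=(x_j+\bar x_j,\ \xi_j-\bar\xi_j)_{j\le k}
\]
Poisson commute. There is thus a fixed word $W$, with $\Psi_W$ linear, which
turns them into position coordinates. We identify the functions and forms on the
two sides by means of $\Psi_W$.

Put $\tilde g=W(g\otimes e)$. Proposition \ref{prop:transport}, applied to
$b\otimes e$, gives a packet $\tilde b$ with
$|\langle\tilde b,\tilde g\rangle|\ge M^{-C}$. On $\tilde b$, the new variables
$\bar x_j,\bar\xi_j$ and their differentials have size at most $M^C$. Let $w$ be
the vector $\zeta$, normalized by the radii $r_1,\dots,r_k$. By \eqref{eq:small}
and the inequality $r_k\ge R^\eta$,
\[
\|w_i\|_{\tilde b}\le M^C,\qquad
\|\dd w_1\wedge\dots\wedge\dd w_{2k}\|_{\tilde b}\le M^CR^{-\eta}.
\]
Now $w$ is a function of the position alone. The tame set
$\Sigma=w(O_{\tilde b})$ has measure at most $M^CR^{-\eta}$: choose a tame section
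of $w$ with values in the unit cube, and apply the area formula to its image,
whose $2k$-dimensional measure is $O(1)$. After multiplying the radii by $M^C$, we
have $\Sigma\subseteq[-1,1]^{2k}$. We apply Proposition \ref{prop:shrink} with
$\theta=R^{-\eta/2}$.

\smallskip
\emph{Step 3: cutting.} For one of the sets $\Sigma_\iota$, the function
$1_{\Sigma_\iota}(w)\tilde b$ has inner product at least $M^{-C}$ with
$\tilde g$. Let $\rho$ be the corresponding number. For each of the
$O(\rho^{-2k})$ cubes $Q$ of a grid of side $\rho$, put
\[
b_Q=1_{\Sigma_\iota\cap Q}(w)\,\tilde b,\qquad g_Q=\chi_Q(w)\,\tilde g,
\]
where $\chi_Q$ is a translate and dilate of a fixed bump function, equal to $1$
on $Q$. Then $\sum\|b_Q\|^2\le1$ and $\sum\|g_Q\|^2\lesssim1$. Discard the cubes
for which one of the two norms is too small, and use the Cauchy--Schwarz
inequality. We find $Q$ such that
\[
\|b_Q\|,\ \|g_Q\|\ge M^{-C}\rho^k,\qquad
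|\langle b_Q,g_Q\rangle|\ge M^{-C}\|b_Q\|\,\|g_Q\|.
\]
By Fourier inversion, $W^{-1}\chi_Q(w)W$ is an integral of phase space
translations against a measure of mass $O(1)$. Each of these is the tensor
product of a unitary operator on the first factor and a unitary operator on the
second. Consequently
\begin{equation}\label{eq:opnorm}
\|W^{-1}g_Q\|_\op\lesssim\nu^{-1/2}.
\end{equation}

Apply Lemmas \ref{lem:charts} and \ref{lem:restrict} to $b_Q/\|b_Q\|$. The charts
that we keep have relative measure at least $M^{-C}\rho^{2k}$ in $O_{\tilde b}$.
We obtain a packet $\hat b$, supported where $w\in\Sigma_\iota\cap Q$, such that
\begin{equation}\label{eq:hat}
|\langle\hat b,g_Q\rangle|\ge M^{-C}\|g_Q\|,\qquad
\|\alpha\|_{\hat b}\lesssim(M^C\rho^{-8k})^{\deg\alpha}\|\alpha\|_{\tilde b}.
\end{equation}

\smallskip
\emph{Step 4: straightening.} On the cell of $\hat b$ we have
$|\bar x_j|,|\bar\xi_j|\le M^C\rho^{-8k}$. In normalized coordinates,
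$(x_j,\xi_j)_{j\le k}$ is therefore at distance at most
$M^C\rho^{-8k}R^{-\eta}$ from $\Sigma_\iota\cap Q$. This is at most $\rho^n$,
because $\rho^{n+8k}\ge\rho^{2n}\ge R^{-\eta/2}$. So $(x_j,\xi_j)_{j\le k}$ lies in
the set $\Psi_U(E'')$ provided by Proposition \ref{prop:shrink}. In other words,
the components of $\Psi_U^{-1}$ have sizes on $\hat b$ at most the radii $r_j''$
of $E''$. These radii are at least $1$.

The word $U$ acts only on $x_1,\dots,x_k$. Put
$g'=U^{-1}W^{-1}g_Q/\|g_Q\|$. Proposition \ref{prop:transport}, applied to
$U^{-1}W^{-1}\hat b$, gives a packet $b'$ with
$|\langle b',g'\rangle|\ge M^{-C}$. It is bounded by the box $E'$ with radii
$M^Cr_j''$ for $j\le k$ and $M^C\rho^{-8k}r_j$ for $j>k$. Since $\Psi_U$ preserves
$\omega^d$, the estimates \eqref{eq:opnorm} and \eqref{eq:hat} yield
\[
|E'|\le M^C\rho^{n-16d^2}|E|,\quad
\|g'\|_\op\le M^C\rho^{-d}\nu^{-1/2},\quad
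v(b')\le M^C\rho^{-16d^2}v(b).
\]
As $M^C\le1/\rho$, this proves \eqref{eq:step}.
\end{proof}

\section{Counting the eigenvalues of polynomial Hamiltonians}\label{sec:proof}

We now prove Theorem \ref{thm:main}. We may assume that $\eps<1$. In both parts,
$M=R^{\eps_1}$, and $\eps_1$ is chosen last so that all the factors $M^C$ are
much smaller than $R^\eps$. This is possible by Remark \ref{rem:constants}, even
though the families of packets depend on $\eps_1$. In the last part of Section
\ref{subsec:lower}, where the word itself depends on $\eps_1$, we use a second
parameter.

\subsection{From cubes to eigenvalues}\label{subsec:lower}

Suppose that $P=P_n(\lambda,R)\ge1$. The union $Y_0$ of all the canonical cubes of
degree $n$ contained in $Y(\lambda,R)$ is tame, and $|Y_0|\ge P$. By definable
choice and a translation of the source, we obtain a tame family of polynomial
symplectic maps $\Phi_z$, indexed by $z\in Y_0$, such that $\Phi_z(0)=z$. Since the
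degrees are bounded,
\[
\Phi_z\big([0,M^4]^{2d}\big)\subseteq Y:=Y(M^C\lambda,M^CR).
\]
Choose a chart $X$, with image $O\subseteq Y_0$ of measure at least $P/M$, on
which the coefficients of $\Phi_z$ are $\mathcal C^1$. The map
\[
Z(s,u)=\Phi_{X(s)}(M^4u),\qquad s,u\in(0,1)^{2d},
\]
is Poisson for $M^{-8}$ times the standard structure in $u$. The determinant of
$\partial_sZ$ is a polynomial of bounded degree in $u$, whose modulus at $u=0$ is
$\asymp|O|$. Its modulus is therefore $\gtrsim|O|$ on half of the cube. Lemma
\ref{lem:thick} gives a thick box $E$ and a word $U$ with
\[
\Psi_U(E)\subseteq Y,\qquad|E|\ge M^{-C}P.
\]

We show that $U^*HU$ has a small Weyl symbol on $E$. Fix $j$ and $z\in E$, and
let $T_z$ be a word which induces the translation by $z$. Put $U'=U_jUT_z$. The
operator $A=U'^*V_jU'$ is a differential operator whose Weyl symbol is a
polynomial of bounded degree. Let $\mu$ be the largest modulus of its
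coefficients. By the equivalence of norms in finite dimension, there is a fixed
finite set of sufficiently smooth piecewise polynomial functions, supported in
$(0,1)^d$, one of which satisfies
\[
\|V_jU'f\|=\|Af\|\gtrsim\mu,\qquad\|V_j^2U'f\|=\|A^2f\|\lesssim\mu^2.
\]
By the Paley--Zygmund inequality, $U'f$ has norm $\gtrsim1$ on a set where
$V_j\gtrsim\mu$.

On the other hand, $0\le V_j\circ\pi\circ\Psi_{U_jU}\le M^C\lambda$ on the thick
box $E$. Thus $V_j\circ\pi\circ\Psi_{U'}$ has size $O(M^C\lambda)$ on the packet
$1_{(0,1)^d}$. Apply Corollary \ref{cor:tail} with a parameter $M'$ which is a
sufficiently small power of $M$. We obtain $\mu\le M^C\lambda$, where $C$ does not
depend on $U$.

The Weyl symbol of $U^*HU$ is hence at most $M^C\lambda$ on $E$. Its coefficient
of $x^\beta\xi^\gamma$ is then at most
$M^C\lambda\prod r_j^{-\beta_j-\gamma_j}$. Let $\mathcal L$ be the span of the
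Hermite functions with indices $k_j<r_j^2$. On $\mathcal L$, the Weyl quantization
of $x^\beta\xi^\gamma$ has norm $O(\prod r_j^{\beta_j+\gamma_j})$. It follows that
$\langle Hf,f\rangle\le M^C\lambda\|f\|^2$ on $U\mathcal L$.

The same argument bounds $|x|^2+|D|^2$ by $M^CR^2$ on $U\mathcal L$, so that
\eqref{eq:confined} holds with $R^{1+\eps}$ in place of $R$. Since
$\dim\mathcal L\gtrsim|E|$, this proves (1).

\subsection{From eigenvalues to cubes}

Let $\mathcal L$ be a subspace as in the definition of $N(\lambda,R)$, of finite
dimension $\nu\ge1$. Consider the product of the projections
\[
1_{|x|\le R},\qquad\mathcal F^{-1}1_{|\xi|\le R}\,\mathcal F,\qquad
U_j^{-1}\,1_{V_j\le\lambda\log R}\,U_j\quad(1\le j\le p).
\]
Write all the words as products of elementary operators, and insert the cutoff
$1_{|x|\le R^C}$ before and after each factor. Call the resulting contraction $S$.

For $C=C(d,m)$ large, $\|Sf-f\|=o(1)\|f\|$ uniformly on $\mathcal L$. For the
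projections, this follows from Chebyshev's inequality and \eqref{eq:confined}.
For the inserted cutoffs, notice that $f$ is within $o(1)\|f\|$ of
$f'=\chi(x/R)\chi(D/R)f$, where $\chi$ is a bump function equal to $1$ on the
unit ball. For each of the words $U'$ which occur,
$\||x|U'f'\|\le R^{C-1}\|f\|$, because $U'^*x_lU'$ is a differential operator of
bounded degree with polynomially bounded coefficients.

The operator $A=S^*S$ thus satisfies $0\le A\le1$ and has at least $\nu$
eigenvalues greater than $1/2$. Let $K_l$ be the kernel of $A^l$. Then
\[
2^{-l}\nu^{1/2}\le\|K_l\|\le R^C.
\]
Hence there is $l$, bounded in terms of $d$, $m$ and $\eps_1$, such that
$\|K_{l+1}\|\ge\|K_l\|/M$. In $A^{l+1}$, every variable undergoes a Fourier
transform, and all the intermediate variables are bounded. Up to a constant
factor, $K_{l+1}$ therefore has the form required in Proposition
\ref{prop:extract}. We obtain a packet $a$ on $\R^d\times\R^d$ such that
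$|\langle K_{l+1},a\rangle|\ge\|K_{l+1}\|/M$. With $g=K_l/\|K_l\|$, and with $A$
acting on the first variable, this reads
\[
|\langle Aa,g\rangle|\ge M^{-2},\qquad\|g\|=1,\qquad\|g\|_\op\lesssim\nu^{-1/2}.
\]

Follow $a$ through the factors of this one copy of $A$. Use Proposition
\ref{prop:transport} for the elementary operators, and Lemma \ref{lem:restrict}
for the cutoffs. The exponents involved depend only on $d$ and $m$. Just after
the cutoff $1_{V_j\le\lambda\log R}$, the size of $V_j\circ\pi$ is at most
$\lambda\log R$, and the remaining factors induce the map $\Psi_{U_j}^{-1}$. The
first two projections are treated in the same way. We obtain a packet $b$ such
that
\[
|\langle b,g\rangle|\ge M^{-C},\qquad\|h\|_b\le M^C\lambda,\qquad
\|x_j\|_b,\ \|\xi_j\|_b\le M^CR.
\]

By Lemma \ref{lem:restrict}(3), we may assume that the chart and the phase of $b$
have tempered derivatives. The function
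$v(s)=\sup_{c\in[-1,1]^{2d}}|Z_b^*\omega^d|(s,c)\gtrsim1$ is then tempered. A
second application of the lemma gives a subpacket $b'$, of side $M^{-C}$, on whose
cube $v(s)\asymp v_0$ for some number $v_0$, and such that
$|\langle b',g\rangle|\ge M^{-C}$. We have $v(b')\le M^Cv_0$. Proposition
\ref{prop:rank} yields
\[
\nu\le M^CR^{\eps/2}v_0.
\]

Choose $M_1=M^C$ such that the cube of $b'$ has measure at least $1/M_1$. For
$s,c\in(0,1)^{2d}$, let $Z(s,c)$ be the projection of $Z_b(s,M_1^8c)$ to the phase
space of the first factor. This map is Poisson for $M_1^{-8}$ times the standard
structure. By \eqref{eq:fibre}, it takes its values in $Y(M^C\lambda,M^CR)$. The
coefficients of $Z^*\omega^d$ are polynomials of bounded degree in $c$. For $s$ in
the cube of $b'$, we therefore have $|Z^*\omega^d|\gtrsim v_0$ for half of the
values of $c$.

Lemma \ref{lem:thick} now gives a thick box $E$ and a word $U$ such that
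\[
\Psi_U(E)\subseteq Y(M^C\lambda,M^CR),\qquad
|E|\ge M^{-C}v_0\ge M^{-C}R^{-\eps/2}\nu.
\]
The degree of $\Psi_U$ is bounded in terms of $d$, $m$ and $\eps$. In particular
$N(\lambda,R)$ is finite, and we may take $\nu=N(\lambda,R)$. The images of the
unit cubes packed in $E$ are disjoint canonical cubes. This proves (2).\qed

\medskip

We end with some comments on the scope of the theorem.

\begin{rems}\
\begin{enumerate}
\item The statement about a single box in Theorem \ref{thm:main}(2) shows that,
up to $R^\eps$, one canonical transformation accounts for all the eigenvalues
below $\lambda$. Logarithmic factors, such as the one in Examples
\ref{ex:simon}, are not detected by our estimates. We do not know whether the
Weyl exponent is always rational.
\item Some restriction on the operator is necessary, since the principle fails
for squares of general polynomials in $x$ and $D$. The operator
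$R(x^2+D^2-1)^2$ on $\R$ has the eigenvalue $0$, whereas the set
$\{R(x^2+\xi^2-1)^2\le R^{1/2}\}$ has area $2\pi R^{-1/4}$. For polynomial
Hamiltonians, Proposition \ref{prop:transport} excludes such cancellations.
\end{enumerate}
\end{rems}

\end{document}
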